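\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newcommand*{\bra}{\langle}
\newcommand*{\ket}{\rangle}
\newcommand*{\TL}{\mathsf{TL}}
\newcommand*{\Str}{\mathcal{S}}
\newcommand*{\E}{\mathcal{E}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Hyperfinite subfactors]{The index problem for hyperfinite subfactors and free orthogonal quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every real number $\lambda \geq 8$ is the index of an irreducible subfactor of the hyperfinite
$\mathrm{II}_1$-factor with Temperley-Lieb-Jones standard invariant. This answers a question of Jones in this range.
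As a consequence, $SU_q(2)$ acts minimally on an injective factor for $0 < |q| \leq \sqrt{2} - 1$.

The main step is to solve the defining relations of a free orthogonal quantum group approximately inside a circular system.
The solutions depend only on the representation category. They can therefore be transported to weighted graphs, where they
yield approximate commuting squares.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be the hyperfinite $\mathrm{II}_1$-factor. Jones proved in \cite{Jones} that the finite indices of subfactors of $R$ form the
set $\{4\cos^2(\pi/k) \mid k \geq 3\} \cup [4,\infty)$. The examples filling the half-line $(4,\infty)$ are reducible, and he asked
for a description of
$$
\mathcal{C}(R) = \{[R:P] \mid P \subset R \text{ a subfactor of finite index with } P' \cap R = \mathbb{C}\}.
$$
Without hyperfiniteness there is no further restriction. For every $\lambda > 4$, Popa \cite{PopaMarkov} constructed an irreducible
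subfactor of index $\lambda$ whose standard invariant is generated by the Jones projections, and by \cite{PS} one can find such
subfactors in $L(\mathbb{F}_\infty)$. Hyperfinite examples have been obtained from group actions, Hecke algebras and commuting
squares, see for instance \cite{GHJ}, \cite{Wenzl}, \cite{Schou}, \cite{Bisch}, \cite{BischCaceres}. As far as we know, these methods
have produced only countably many index values. Popa has conjectured that $\mathcal{C}(R)$ is the set of squared norms of
connected, possibly infinite, bipartite graphs \cite{PopaRep}. This set contains $[2 + \sqrt{5}, \infty)$ by a theorem of
Shearer \cite{Shearer}.

In this paper we prove that
$$
[8, \infty) \subset \mathcal{C}(R),
$$
and that each of these values is attained by a subfactor with principal graph $A_\infty$. In particular, $\mathcal{C}(R)$ contains
transcendental numbers, and Popa's conjecture holds from $8$ onwards. Our estimates do not reach the interval $(4,8)$, and we make
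no claim about it. As an application we obtain minimal actions of $SU_q(2)$ on injective factors for $0 < |q| \leq \sqrt{2} - 1$. Here the
usual construction by infinite tensor products fails, as shown by Izumi \cite{Izumi}.

Our starting point is the free orthogonal quantum group $\mathbb{F}O(n)$, whose group algebra is generated by the entries of a unitary
$n \times n$-matrix $u$ satisfying $u = \overline{u}$. In his proof of the Baum-Connes conjecture for these quantum groups, Voigt
\cite{Voigt} reduces the problem to one which depends only on the representation category, and then changes the fiber functor using
the theory of monoidal equivalence \cite{BdRV}. We follow the same principle with weighted graphs in place of fiber functors. For a
graph of norm $\delta$, which need not be an integer, the analogue of a unitary with $u = \overline{u}$ is a biunitary connection in the
sense of Ocneanu, see \cite{EK}. Exact finite dimensional connections are hard to find. However, we show that it is enough to have
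a sequence of unitaries over $R$ for which the errors $\|u - \overline{u}\|_2$ are summable.

We find such unitaries in a free circular system and then move them to $R$ using Voiculescu's matrix models. The crucial point is
that for $\delta \geq 2\sqrt{2}$ the function $\|u - \overline{u}\|_2$ has no local minima with positive value, provided that $u$ is built
from the circular generators by planar operations and that new generators may be added. The direction of descent is a sum of long
words in $u$ surrounding a new circular variable.

Several ingredients have antecedents. The circular systems over graphs are of the kind used by Guionnet, Jones and Shlyakhtenko \cite{GJS}. For an exact
solution, the operator $\Theta$ in our second variation is a version of the edge reversing operator of the quantum Cayley tree, and
our test vectors are modelled on its shift structure, which was found by Vergnioux \cite{Vergnioux} and studied further in \cite{BV}.
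Descent along almost flat random directions is familiar from the study of random polynomial equations \cite{MS}. The passage to $R$
combines Ocneanu's compactness argument with an infinite product construction as in \cite{Vaes}. For integral $\delta \geq 4$,
approximate solutions are already provided by the Connes embedding property of $\mathbb{F}O(n)$ \cite{BCV}. See also \cite{Kitamura}
for a recent use of free quantum groups in the construction of actions on classifiable $C^*$-algebras.

The paper is organized as follows. Section \ref{sectl} reviews the Temperley-Lieb category and its realization on weighted graphs.
In section \ref{secplanar} we set up a calculus for matrices indexed by paths and introduce planar tensors. Section \ref{secreal}
contains the variational argument. In section \ref{seclimit} we construct bimodules over $R$, and the main results are derived in
section \ref{secapp}.

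Inner products are linear in the second variable. We write $\otimes$ for the tensor product in a tensor category, of von Neumann
algebras, and of Hilbert modules.

\section{The Temperley-Lieb category and weighted graphs} \label{sectl}

In this section we collect some standard facts, see \cite{GHJ}, \cite{EK}, \cite{DCY}. Throughout the paper we fix
$\delta > 2$ and write $\delta = q + q^{-1}$ with $0 < q < 1$. Note that $\delta \geq 2\sqrt{2}$ iff $q \leq \sqrt{2} - 1$.

Let $\TL$ be the $C^*$-tensor category generated by an object $H$ and a morphism $t \in \Mor(\mathbf{1}, H \otimes H)$ satisfying
\begin{equation} \label{eqtl}
t^* t = \delta, \qquad (t^* \otimes 1)(1 \otimes t) = 1.
\end{equation}
We write $H^m$ for the tensor powers of $H$ and $1_m$ for their identity morphisms. Moreover $t_m \in \Mor(\mathbf{1}, H^{2m})$
denotes $m$ nested copies of $t$, and $\Tr$ is the categorical trace.

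The Jones-Wenzl projections $f_m \in \End(H^m)$ define pairwise inequivalent irreducible objects of dimension
$$
d_m = \Tr(f_m) = \frac{q^{-m-1} - q^{m+1}}{q^{-1} - q}.
$$
We have $d_{m-1} \leq q\, d_m$ and $d_m d_{m+2} = d_{m+1}^2 - 1$. The projection $f_m$ is central in $\End(H^m)$, it is invariant under
reflections, and it is dominated by $f_{m-1} \otimes 1$ and $1 \otimes f_{m-1}$. Its partial trace over the first or the last strand is
$(d_m/d_{m-1}) f_{m-1}$. Finally,
\begin{equation} \label{eqiota}
\iota = (d_{m-1}/d_m)^{1/2} (f_m \otimes 1)(1_{m-1} \otimes t)
\end{equation}
satisfies $\iota^* \iota = f_{m-1}$ and $f_m \otimes 1 = f_{m+1} + \iota \iota^*$.

By a graph we mean a countable set of vertices together with a set of oriented edges, source and range maps $s, r$, and an involution
$e \mapsto \overline{e}$ of the edges exchanging $s$ and $r$. We use the same notation for paths, and regard vertices as paths of
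length zero.

\begin{definition}
A $\delta$-graph is a graph of bounded degree with positive weights $\mu_v$ on the vertices such that
$$
\sum_{s(e) = v} \mu_{r(e)} = \delta \mu_v \text{ for all } v, \qquad \sum_v \mu_v < \infty, \qquad \sum_v \mu_v^2 = 1.
$$
\end{definition}

The weights of adjacent vertices differ by a factor of at most $\delta$. The basic example for $\delta = n$ is the graph with one vertex
and $n$ loops $e = \overline{e}$. For general $\delta$ we use the construction in \cite{Shearer}.

\begin{lemma} \label{lemgraph}
For every $\delta \geq 2\sqrt{2}$ there exists a $\delta$-graph.
\end{lemma}

\proof We take a half-line with vertices $0, 1, 2, \dots$ and attach $k_i$ leaves of weight $\mu_i/\delta$ to the vertex $i$. Starting
from $\mu_{-1} = 0$ and $\mu_0 = 1$ we define recursively
$$
y_i = \delta - \mu_{i-1}/\mu_i, \qquad k_i = \lfloor \delta (y_i - q) \rfloor, \qquad \mu_{i+1} = (y_i - k_i/\delta)\, \mu_i.
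$$
Then $q \leq \mu_{i+1}/\mu_i < q + \delta^{-1}$. Hence $y_{i+1} \geq q$, and $0 \leq k_i \leq \delta^2$ for all $i$. The eigenvalue
equation holds by construction. Since $q + \delta^{-1} < 1$ the weights are summable, and it remains to normalize them. \qed

Let us fix a $\delta$-graph. Every $S \in \Mor(H^b, H^a)$ is represented by a scalar matrix $(S_{\alpha\beta})$, indexed by paths $\alpha$
of length $a$ and $\beta$ of length $b$, whose entries vanish unless $\alpha$ and $\beta$ have the same source and the same range. Tensor
products correspond to concatenation of paths, and the nonzero entries of $t_m$ are
$$
(t_m)_{\alpha \overline{\alpha}, s(\alpha)} = (\mu_{r(\alpha)}/\mu_{s(\alpha)})^{1/2}.
$$
Let $\Str_m$ be the algebra of all bounded scalar matrices indexed by pairs of paths of length $m$ with common source and common range. It
contains $\End(H^m)$, and
$$
\Tr(S) = \sum_\alpha \mu_{s(\alpha)} \mu_{r(\alpha)} S_{\alpha\alpha}
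$$
extends the categorical trace. Since $\Str_m$ is a product of finite dimensional algebras and $\Tr$ is finite, the unit ball of $\Str_m$
is compact for the norm $\|S\|_2 = \Tr(S^* S)^{1/2}$.

\section{Planar tensors} \label{secplanar}

In this section we introduce the analogue of matrices over a von Neumann algebra for a $\delta$-graph. We then single out a class of
such matrices which satisfies Schur orthogonality relations.

Let $N$ be a von Neumann algebra with a finite faithful normal trace $\tau$, not necessarily normalized. We assume that $N$ contains
orthogonal projections $p_{vw}$ with sum $1$, indexed by pairs of vertices, such that $\tau(p_{vw}) = \mu_v \mu_w$. A \emph{tensor of type}
$(a,b)$ over $N$ is a uniformly bounded family
$$
x_{\alpha\beta} \in p_{s(\alpha) s(\beta)} \, N \, p_{r(\alpha) r(\beta)}
$$
indexed by paths $\alpha$ of length $a$ and $\beta$ of length $b$. For fixed $r(\alpha) = v$ and $s(\beta) = w$ these entries form a
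finite matrix
$$
x^{vw} : \bigoplus_{s(\beta) = w} p_{v\, r(\beta)} \longrightarrow \bigoplus_{r(\alpha) = v} p_{s(\alpha) w}
$$
between projections of trace $\delta^b \mu_v \mu_w$ and $\delta^a \mu_v \mu_w$. Adjoints, products, operator norms and unitarity refer to
the direct sum of these blocks. Morphisms of $\TL$ and elements of $\Str_m$ act on tensors by matrix multiplication, from the left on the
rows and from the right on the columns. We equip the block diagonal operators with the trace
$\Tr = \sum_{v,w} \mu_v \mu_w (\tr \otimes \tau)$, where $\tr$ is the unnormalized matrix trace. This agrees with the previous trace on
the row and column copies of $\Str_m$. We set
$$
\bra x, y \ket = \Tr(x^* y) = \sum_{\alpha, \beta} \mu_{r(\alpha)} \mu_{s(\beta)} \, \tau(x_{\alpha\beta}^* y_{\alpha\beta}),
\qquad \|x\|_2 = \bra x, x \ket^{1/2}.
$$
The tensor product and the conjugate are defined by
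$$
(x \boxtimes y)_{\alpha\alpha', \beta\beta'} = x_{\alpha\beta}\, y_{\alpha'\beta'}, \qquad
\overline{x}_{\alpha\beta} = \biggl(\frac{\mu_{s(\alpha)} \mu_{r(\beta)}}{\mu_{r(\alpha)} \mu_{s(\beta)}}\biggr)^{1/2}
\bigl(x_{\overline{\alpha}\, \overline{\beta}}\bigr)^*.
$$
Each block of $x \boxtimes y$ is the product of a direct sum of blocks of $x$ and a direct sum of blocks of $y$. In particular,
$x \boxtimes y$ is unitary if $x$ and $y$ are. Conjugation is an antilinear involution satisfying
\begin{equation} \label{eqconj}
\overline{x \boxtimes y} = \overline{y} \boxtimes \overline{x}, \qquad \bra \overline{x}, \overline{y} \ket = \bra y, x \ket.
\end{equation}
If $y$ has type $(a,b)$, and $x, z$ have types such that the products are defined, then
\begin{gather}
(x \boxtimes \overline{y})\, t_b = (x y^* \otimes 1_a)\, t_a, \qquad
t_a^* (\overline{y} \boxtimes z) = t_b^* (1_b \otimes y^* z), \label{eqbend} \\
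x y^* z = (1 \otimes t_a^*)(x \boxtimes \overline{y} \boxtimes z)(t_b \otimes 1). \label{eqtriple}
\end{gather}
Moreover, for $y$ of type $(1,1)$ we have
\begin{equation} \label{eqfrob}
\begin{split}
\bra x, (1 \otimes t^*)(z \boxtimes y)(1 \otimes t) \ket &= \bra x \boxtimes \overline{y}, z \ket, \\
\bra x, (t^* \otimes 1)(y \boxtimes z)(t \otimes 1) \ket &= \bra \overline{y} \boxtimes x, z \ket.
\end{split}
\end{equation}
Here $1$ stands for the identity on the remaining strands. Each of these identities is verified by inserting the definitions and using the
trace property of $\tau$.

We think of a tensor as a box with $a$ row strands at the top and $b$ column strands at the bottom. Then $\boxtimes$ is juxtaposition,
conjugation is reflection in a vertical line, and Temperley-Lieb diagrams can be attached above and below. By \eqref{eqbend} and
\eqref{eqtriple}, matrix products are obtained by joining strands. For the graph with one vertex and $n$ loops, a tensor is an ordinary
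matrix over $N$, and joining two strands means summing over an index. The reader may find it helpful to keep this case in mind.

\begin{lemma} \label{lemcup}
If $u$ is a unitary tensor of type $(1,1)$ then
$$
\|(u \boxtimes u) t - t\|_2 = \|u - \overline{u}\|_2.
$$
\end{lemma}

\proof We have $(u \boxtimes \overline{u}) t = t$ by \eqref{eqbend}. Hence
$(u \boxtimes u) t - t = (u(\overline{u} - u)^* \otimes 1) t$, and bending a strand preserves the $2$-norm. \qed

We now specify $N$. Let $D$ be the abelian von Neumann algebra with minimal projections $p_{vw}$, and let $N = D * L(\mathbb{F}_\infty)$ be
the tracial free product, with $\tau$ scaled such that $\tau(p_{vw}) = \mu_v \mu_w$. In $L(\mathbb{F}_\infty)$ we choose $*$-free circular
elements $z^{(i)}_{ef}$, indexed by $i \geq 1$ and pairs of edges, of variance $\tau(1)$ with respect to the normalized trace. We define
tensors of type $(1,1)$ by
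$$
c^{(i)}_{ef} = (\mu_{r(e)} \mu_{s(f)})^{-1/2} \, p_{s(e) s(f)} \, z^{(i)}_{ef} \, p_{r(e) r(f)}.
$$
The entries are uniformly bounded since $\|p z^{(i)}_{ef} p'\| \leq \tau(p)^{1/2} + \tau(p')^{1/2}$ for projections $p, p' \in D$.
They form a $D$-valued circular system \cite{Shlyakhtenko}.

Let $N_k$ be the von Neumann algebra generated by $D$ and the entries of $c^{(1)}, \dots, c^{(k)}$. We apply the trace preserving conditional
expectations $E_k: N \rightarrow N_k$ to tensors entrywise, and we write $E = E_0$. For $c = c^{(k+1)}$ and a tensor $x$ over $N_k$,
freeness gives $E_k(c \boxtimes x \boxtimes c) = 0$ and
\begin{equation} \label{eqwick}
E_k(c \boxtimes x \boxtimes \overline{c}) = E_k(\overline{c} \boxtimes x \boxtimes c) = \widehat{E(x)}.
\end{equation}
Here $\widehat{E(x)}$ is obtained from $E(x)$ by adding one arc around the row strands and one around the column strands. Explicitly, if
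$E(x_{\alpha\beta}) = \kappa_{\alpha\beta} p_{r(e) r(f)}$, then its entry at $(e \alpha \overline{e}, f \beta \overline{f})$ is
$$
\kappa_{\alpha\beta} \, (\mu_{r(e)} \mu_{r(f)})^{1/2} (\mu_{s(e)} \mu_{s(f)})^{-1/2} p_{s(e) s(f)},
$$
and all other entries vanish.

\begin{definition}
A tensor over $N_k$ is called planar if it is a $\|\cdot\|_2$-limit of linear combinations of tensors $S w T$. Here $S, T$ are morphisms of $\TL$,
and $w$ is a $\boxtimes$-product, possibly empty, of the tensors $c^{(1)}, \dots, c^{(k)}$ and their conjugates.
\end{definition}

Planar tensors are stable under $\boxtimes$, conjugation and the action of $\TL$, since these operations are $\|\cdot\|_2$-continuous in each
variable. By \eqref{eqtriple} they are also stable under $(x,y,z) \mapsto x y^* z$. Thus the planar tensors of a given type over $N_k$ form an
off-diagonal corner of a finite von Neumann algebra, whose diagonal corners contain the row and column actions of $\TL$. In particular, we may
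take polar decompositions.

\begin{lemma} \label{lemschur}
If $x$ is planar of type $(a,b)$, then $E(x)$ is a linear combination of tensors $S T$ with $S \in \Mor(\mathbf{1}, H^a)$ on the rows and
$T \in \Mor(H^b, \mathbf{1})$ on the columns.

In particular, let $x = f_l x f_l$ and $y = y f_m$ be planar of types $(l,l)$ and $(m,m)$. Then $E(\overline{x} \boxtimes y)$ and
$E(y \boxtimes \overline{x})$ vanish for $l \neq m$. For $l = m$ they are equal to $d_m^{-2} \bra x, y \ket$ times the diagram which joins
the two groups of row strands through $f_m$ and the two groups of column strands through $f_m$.
\end{lemma}

\proof The expectation of a word in the tensors $c^{(i)}$ and their conjugates is a sum over noncrossing pairings of the letters. By the
covariance computed in \eqref{eqwick}, each pairing contributes the corresponding diagram on the rows and on the columns. The first assertion follows
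since the span in question is finite dimensional.

In the second assertion, the column diagram is a morphism between the irreducible objects $f_l$ and $f_m$. For $l = m$ both diagrams are
multiples of $f_m$, and the constant is found by closing all strands. \qed

\begin{lemma} \label{lemstart}
There exists a planar unitary of type $(1,1)$.
\end{lemma}

\proof Let $c = c^{(1)}$. Every noncrossing pairing contributes $\delta^{k+1}$ to $\Tr((c^* c)^k)$. Hence $c^* c$ and $c c^*$ have a scaled free
Poisson distribution of rate $1$, which has no atom at $0$. It follows that the polar part of $c$ is unitary. \qed

\section{Almost real unitaries} \label{secreal}

In this section we solve the relation $u = \overline{u}$ approximately. For a unitary tensor $u$ of type $(1,1)$ we consider
$$
\phi(u) = \frac{1}{2\delta} \|u - \overline{u}\|_2^2 = 1 - \frac{1}{\delta} \operatorname{Re} \bra u, \overline{u} \ket \in [0,2].
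$$
Let us fix a planar unitary $u$ over $N_k$ and abbreviate $\phi = \phi(u)$.

If $\phi = 0$, then the compression of $u^{\boxtimes m}$ to $f_m$ is unitary. In general we replace these compressions by unitaries
one letter at a time. The next lemma shows that the errors do not accumulate.

\begin{lemma} \label{lemwords}
There are planar tensors $A_m, B_m$ of type $(m,m)$ over $N_k$, which are unitaries from the column copy of $f_m$ to the row copy of $f_m$, such that
$$
\bra A_{m+1}, u \boxtimes A_m \ket = d_{m+1} (1 - \epsilon'_m), \qquad
\bra B_{m+1}, B_m \boxtimes u \ket = d_{m+1} (1 - \epsilon_m)
$$
with $0 \leq \epsilon_m, \epsilon'_m \leq q^2 (1 - q)^{-2} \phi$ for all $m \geq 0$.
\end{lemma}

\proof We set $B_0 = 1$ and $B_1 = u$, so that $\epsilon_0 = 0$. Assume that $B_0, \dots, B_m$ have been constructed for some $m \geq 1$. Then
$W = B_m \boxtimes u$ is a unitary between the two copies of $f_m \otimes 1 = f_{m+1} + \iota \iota^*$, with $\iota$ as in \eqref{eqiota}. Let
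$$
W_+ = f_{m+1} W f_{m+1}, \qquad W_0 = \iota^* W f_{m+1}, \qquad W_- = \iota^* W \iota.
$$
The two copies of $\iota \iota^*$ are equivalent via $\iota B_{m-1} \iota^*$. By finiteness, the two copies of $f_{m+1}$ are equivalent as well.
Hence we find a planar unitary $B_{m+1}$ between them such that $W_+ = B_{m+1} |W_+|$. This gives $\bra B_{m+1}, W \ket = \Tr |W_+|$, and
in particular $\epsilon_m \geq 0$.

Unitarity of $W$ implies
$$
f_{m+1} - W_+^* W_+ = W_0^* W_0, \qquad f_{m-1} - W_- W_-^* = W_0 W_0^*.
$$
Applying the function $x \mapsto 1 - \sqrt{1 - x}$ and taking traces we obtain
$$
d_{m+1} \epsilon_m = d_{m+1} - \Tr |W_+| = d_{m-1} - \Tr |W_-|.
$$
According to \eqref{eqiota} and \eqref{eqfrob} we have
$$
\Tr |W_-| \geq \operatorname{Re} \bra B_{m-1}, W_- \ket
= \frac{d_{m-1}}{d_m} \operatorname{Re} \bra B_{m-1} \boxtimes \overline{u}, B_m \ket.
$$
Next observe that
$$
\|(B_{m-1} \boxtimes y) f_m\|_2^2 = \Tr(f_m (1_{m-1} \otimes y^* y)) = \frac{d_m}{\delta} \|y\|_2^2
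$$
for every tensor $y$ of type $(1,1)$. Hence the three vectors
$$
(B_{m-1} \boxtimes \overline{u}) f_m, \qquad (B_{m-1} \boxtimes u) f_m, \qquad B_m
$$
all have norm $d_m^{1/2}$. The distance between the first two is $(2 d_m \phi)^{1/2}$, and the distance between the last two is
$(2 d_m \epsilon_{m-1})^{1/2}$. We conclude
$$
\epsilon_m \leq \frac{d_{m-1}}{d_{m+1}} \cdot \frac{1}{2 d_m} \|(B_{m-1} \boxtimes \overline{u}) f_m - B_m\|_2^2
\leq q^2 \bigl(\sqrt{\phi} + \sqrt{\epsilon_{m-1}}\bigr)^2,
$$
and induction yields $\sqrt{\epsilon_m} \leq q (1 - q)^{-1} \sqrt{\phi}$.

The tensors $A_m$ are obtained in the same way from $W = u \boxtimes A_m$. In this case one uses the mirror image of $\iota$, the second
identity in \eqref{eqfrob}, and the formula
$$
\|f_m (y \boxtimes A_{m-1})\|_2^2 = \Tr(f_m (y y^* \otimes 1_{m-1})) = \frac{d_m}{\delta} \|y\|_2^2.
$$
This finishes the proof. \qed

For a tensor $\xi$ of type $(1,1)$ we define
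$$
\Theta \xi = u\, \overline{\xi}^{\,*} u = (1 \otimes t^*)(u \boxtimes \xi \boxtimes u)(t \otimes 1),
$$
compare \eqref{eqtriple}. In the case of ordinary matrices this reads $(\Theta \xi)_{ij} = \sum_{k,l} u_{ik} \xi_{lk} u_{lj}$.

Let $c = c^{(k+1)}$ be a new circular tensor, and consider the planar tensors
$$
\xi_m = (1 \otimes t_m^*)(f_{m+1} \otimes 1_m)\, (A_m \boxtimes c \boxtimes B_m)\, (1_m \otimes f_{m+1})(t_m \otimes 1)
$$
of type $(1,1)$. We normalize them by setting $\zeta_m = \delta^{1/2} (d_m/d_{m+1})\, \xi_m$.

\begin{lemma} \label{lemshift}
The expectations $E_k(\zeta_l^* \zeta_m)$ and $E_k(\zeta_l \zeta_m^*)$ are equal to $1$ for $l = m$ and vanish otherwise. Moreover
$\bra \zeta_l, \Theta \zeta_m \ket = 0$ for $l \neq m + 1$, and
$$
\bra \zeta_{m+1}, \Theta \zeta_m \ket = \delta\, (1 - d_{m+1}^{-2}) (1 - \epsilon'_m)(1 - \epsilon_m).
$$
\end{lemma}

\proof Consider a tensor of the form
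$$
\eta = (1 \otimes t_m^*)(g \otimes 1_m)\, (x \boxtimes c \boxtimes y)\, (1_m \otimes g')(t_m \otimes 1).
$$
Here $x = x f_m$ and $y$ are planar of type $(m,m)$ over $N_k$, and $g, g' \in \End(H^{m+1})$ are projections dominating $f_{m+1}$. Clearly
$\xi_m$ is of this form. The same is true for $\Theta \xi_{m-1}$, with
$$
x = (u \boxtimes A_{m-1}) f_m, \qquad y = B_{m-1} \boxtimes u, \qquad g = 1 \otimes f_m, \qquad g' = f_m \otimes 1.
$$
Indeed, the factor $f_m$ in $x$ is obtained by sliding a copy of the projection $f_m$ in $g'$ along $t_m$.

By \eqref{eqbend}, the product $\xi_l^* \eta$ arises from the word
$$
\overline{B_l} \boxtimes \overline{c} \boxtimes \overline{A_l} \boxtimes x \boxtimes c \boxtimes y
$$
by attaching diagrams. We compute $E_k$ of the four middle letters using \eqref{eqwick} and lemma \ref{lemschur}. The result is zero for
$l \neq m$. For $l = m$ we get the factor $d_m^{-2} \bra A_m, x \ket$, and the strands of $\overline{c} \boxtimes \overline{A_m}$ are joined to
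those of $x \boxtimes c$. The copies of $f_m$ on these strands are absorbed by $f_{m+1}$.

What remains on the rows is $f_{m+1} g = f_{m+1}$ with its first strand closed. This equals $(d_{m+1}/d_m) f_m$, and it joins the rows of
$\overline{B_m}$ and $y$ to form the product $B_m^* y$. On the columns, the first $m$ strands of $f_{m+1}$ are joined to those of $g'$. We
obtain
\begin{equation} \label{eqdensity}
E_k(\xi_m^* \eta) = \frac{d_{m+1}}{d_m^3} \bra A_m, x \ket \,
(\Tr_m \otimes \id)\bigl(f_{m+1} (1 \otimes B_m^* y)\, g'\bigr),
\end{equation}
where $\Tr_m \otimes \id$ is the partial trace over the first $m$ strands.

For $\eta = \xi_m$ we have $\bra A_m, A_m \ket = d_m$ and $B_m^* B_m = f_m$. Then \eqref{eqdensity} reduces to the scalar
$d_{m+1}^2/(\delta d_m^2)$, which proves the assertion on $E_k(\zeta_l^* \zeta_m)$. The computation of $E_k(\zeta_l \zeta_m^*)$ is the same with the
diagrams rotated by $\pi$. In this case lemma \ref{lemschur} is applied to $B_l \boxtimes \overline{B_m}$, the column diagram reduces to
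$(d_{m+1}/d_m) f_m$, and one uses $A_m A_m^* = f_m$.

Finally, taking the trace in \eqref{eqdensity} gives
$$
\bra \xi_m, \eta \ket = \frac{d_{m+1}^2}{d_m^4} \bra A_m, x \ket \bra B_m, y \ket.
$$
Hence $\bra \xi_{m+1}, \Theta \xi_m \ket = (d_{m+2}/d_{m+1})^2 (1 - \epsilon'_m)(1 - \epsilon_m)$. The claim follows from
$d_m d_{m+2} = d_{m+1}^2 - 1$. \qed

We are now ready to prove the main result of this section.

\begin{theorem} \label{thmreal}
Let $\delta \geq 2\sqrt{2}$. For every $\epsilon > 0$ there exists a planar unitary $u$ of type $(1,1)$ over some $N_k$ such that
$\|u - \overline{u}\|_2 < \epsilon$.
\end{theorem}

\proof Let $\phi_0$ be the infimum of $\phi(u)$ over all $k$ and all planar unitaries $u$ over $N_k$, and assume $\phi_0 > 0$. We fix
$L$ such that $L^{-1} + d_L^{-2} \leq \phi_0^2/8$.

Let $u$ be a planar unitary over $N_k$. With the above notation we set
$$
\xi = L^{-1/2} \sum_{m = L}^{2L - 1} (-1)^m \zeta_m.
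$$
Lemma \ref{lemshift} shows $E_k(\xi^* \xi) = 1$ and $E_k(\xi \xi^*) = 1$. Since $q \leq \sqrt{2} - 1$ we have $q^2 (1 - q)^{-2} \leq 1/2$, so that
$\epsilon_m, \epsilon'_m \leq \phi/2 \leq 1$ by lemma \ref{lemwords}. Using lemma \ref{lemshift} again we get
\begin{equation} \label{eqgain}
-\frac{1}{\delta} \bra \xi, \Theta \xi \ket \geq (1 - L^{-1})(1 - d_L^{-2}) \Bigl(1 - \frac{\phi}{2}\Bigr)^2
\geq 1 - \phi + \frac{\phi_0^2}{8}.
\end{equation}

Now let $h = u^* \xi + \xi^* u$ and $u_\theta = u \exp(i \theta h)$ for $\theta \in [0,1]$. These are planar unitaries over $N_{k+1}$. The
operator norm of $h$ is bounded by a constant depending only on $L$ and the graph. Indeed, the entries of $u, A_m, B_m$ have norm at most $1$, and
each entry of $\xi_m$ is a sum of a bounded number of products with bounded coefficients.

We expand $\operatorname{Re} \bra u_\theta, \overline{u_\theta} \ket$ in $\theta$. The linear term vanishes since $E_k(h) = 0$. By
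\eqref{eqconj}, the coefficient of $\theta^2$ is
$$
-\operatorname{Re} \bra u h, \overline{u h} \ket - \operatorname{Re} \bra u h^2, \overline{u} \ket.
$$
Only terms containing both $c$ and $\overline{c}$ contribute to these expressions. Hence
$$
E_k(h^2) = u^* E_k(\xi \xi^*) u + E_k(\xi^* \xi) = 2,
$$
and since $u h = \xi + u \xi^* u$ we find
$$
\operatorname{Re} \bra u h, \overline{u h} \ket = 2 \operatorname{Re} \bra \overline{\xi}, u \xi^* u \ket
= 2 \operatorname{Re} \Tr\bigl(\xi^* u\, \overline{\xi}^{\,*} u\bigr) = 2 \bra \xi, \Theta \xi \ket.
$$
Combining this with \eqref{eqgain} yields
$$
\phi(u_\theta) \leq \phi + 2 \theta^2 \Bigl(\frac{1}{\delta} \bra \xi, \Theta \xi \ket + 1 - \phi\Bigr) + C \theta^3
\leq \phi - \frac{\phi_0^2}{4} \theta^2 + C \theta^3,
$$
with a constant $C$ independent of $u$ and $k$. For small $\theta > 0$ the value of $\phi$ therefore drops by a positive amount which does not
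depend on $u$. This contradicts the definition of $\phi_0$. \qed

\section{Bimodules over the hyperfinite factor} \label{seclimit}

In this section we assume $\delta \geq 2\sqrt{2}$ and construct an action of $\TL$ on $R$. We fix a $\delta$-graph according to lemma \ref{lemgraph}.

Let $K$ be a hyperfinite $\mathrm{II}_1$-factor with a trace $\tau$ of total mass $(\sum_v \mu_v)^2$. We choose a trace preserving unital
embedding $D \subset K$, so that we can consider tensors over $K$. For a unitary tensor $u$ of type $(1,1)$, over $N$ or over $K$, we define
$\Psi_u: \Str_m \rightarrow \Str_m$ by
$$
\Tr(S^* \Psi_u(T)) = \bra u^{\boxtimes m} S, T u^{\boxtimes m} \ket
$$
for all $S \in \Str_m$. This is conjugation by $u^{\boxtimes m}$ followed by a trace preserving conditional expectation. Hence $\Psi_u$ is
contractive for both the operator norm and the $2$-norm.

\begin{prop} \label{propmicro}
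There exist unitary tensors $u_1, u_2, \dots$ of type $(1,1)$ over $K$ with the following properties.
\begin{enumerate}
\item[a)] $\|u_j - \overline{u_j}\|_2 \leq 2^{-j}$.
\item[b)] For $0 \leq m \leq j$ and every $T$ in the unit ball of $\Str_m$, the $\|\cdot\|_2$-distance from $\Psi_{u_j}(T)$ to $\End(H^m)$ is at
most $2^{-j}$.
\end{enumerate}
\end{prop}

\proof By theorem \ref{thmreal} we find a planar unitary $u$ with $\|u - \overline{u}\|_2 < 2^{-j}$. The pairing defining $\Psi_u(T)$ is obtained
from $E(\overline{u^{\boxtimes m}} \boxtimes u^{\boxtimes m})$ by pairing the rows with $T$ and the columns with $S$. Lemma \ref{lemschur} therefore
shows that $\Psi_u(T) \in \End(H^m)$ for all $m$ and all $T \in \Str_m$.

By Voiculescu's asymptotic freeness theorem \cite{VDN}, the algebra $N = D * L(\mathbb{F}_\infty)$ embeds into an ultrapower $K^\omega$. Since $D$ is
atomic and abelian, we may assume after conjugating by a unitary that the embedding is the given one on $D$. Every block $u^{vw}$ is a unitary between
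two projections of equal trace in a matrix algebra over $D$, so it lifts to a sequence of unitaries between the same projections over $K$. In this way
we obtain unitary tensors $u^{(n)}$ over $K$ whose entries represent those of $u$.

The numbers $\phi(u^{(n)})$ and $\Tr(S^* \Psi_{u^{(n)}}(T))$ are sums of traces of words in the entries, and these sums converge uniformly in $n$. Hence they
converge along $\omega$ to the corresponding numbers for $u$. Since the unit ball of $\Str_m$ is compact and all the maps are contractions, $\Psi_{u^{(n)}}$
converges to $\Psi_u$ in the $2$-norm, uniformly on this ball. It remains to set $u_j = u^{(n)}$ for a suitable $n$. \qed

We shall work with finitely generated projective right Hilbert modules over a finite von Neumann algebra, equipped with a normal left action. These form
a $C^*$-tensor category. We write $(x|y)$ for the algebra valued inner product and $\|x\|_2$ for the norm obtained by composing it with the trace.

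\begin{theorem} \label{thmbimodule}
Let $\delta \geq 2\sqrt{2}$. There exists a fully faithful unitary tensor functor from $\TL$ to the category of finite index bimodules over $R$.
\end{theorem}

\proof We begin by constructing the algebra. Let $R_0$ be a hyperfinite $\mathrm{II}_1$-factor with a trace $\tau$ of total mass $\sum_v \mu_v$, and let
$e_0(v) \in R_0$ be orthogonal projections with $\tau(e_0(v)) = \mu_v$. We define
$$
R_j = R_{j-1} \otimes K, \qquad e_j(v) = \sum_w e_{j-1}(w) \otimes p_{vw}
$$
and equip $R_j$ with the product trace. The projections $e_j(v)$ are mutually orthogonal, and $\tau(e_j(v)) = \mu_v$ because $\sum_w \mu_w^2 = 1$. Consider
the von Neumann algebras
$$
P_j = \bigoplus_v e_j(v) R_j e_j(v)
$$
with the tracial states $a \mapsto \sum_v \mu_v \tau(a_v)$. The formula
$$
a \mapsto \Bigl(\sum_w a_w \otimes p_{vw}\Bigr)_v
$$
defines a trace preserving inclusion $P_{j-1} \subset P_j$. Let $P$ be the tracial completion of $\bigcup_j P_j$. It is a hyperfinite von Neumann algebra with separable
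predual.

Next we construct the bimodule. Let $X_j^m$ be the space of all bounded families
$$
x_\alpha \in e_j(s(\alpha)) R_j\, e_j(r(\alpha))
$$
indexed by paths of length $m$. This is a $P_j$-bimodule with inner product $(x|y)_v = \sum_{r(\alpha) = v} x_\alpha^* y_\alpha$. As a right module it has
dimension $\delta^m$ over each central summand of $P_j$, so it is finitely generated projective. Multiplication identifies $X_j^m$ with the $m$-th tensor power of
$X_j^1$. Since $R_j$ is a factor, the algebra of bimodule endomorphisms of $X_j^m$ is $\Str_m$. The canonical trace on $\E_j^m = \End_{P_j}(X_j^m)$, the algebra
of right module maps, restricts to $\Tr$ on $\Str_m$ and to $\delta^m$ times the given trace on $P_j$.

Using the unitaries from proposition \ref{propmicro} we define $X_{j-1}^m \rightarrow X_j^m$ by
$$
x \mapsto \Bigl(\sum_\beta x_\beta \otimes (u_j^{\boxtimes m})_{\alpha\beta}\Bigr)_\alpha.
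$$
These are $P_{j-1}$-bimodule maps which are compatible with tensor products. Since $u_j^{\boxtimes m}$ is unitary, they preserve the inner products and induce
isomorphisms $X_{j-1}^m \otimes_{P_{j-1}} P_j \cong X_j^m$. We regard them as inclusions and set
$$
X^m = X_0^m \otimes_{P_0} P \cong X_j^m \otimes_{P_j} P.
$$
The algebras $\E_j^m$ form an increasing sequence with weakly dense union in $\End_P(X^m)$, and their traces are compatible. The left actions of the algebras $P_j$ are
compatible as well, and they scale the trace by $\delta^m$. Hence they extend to a normal left action of $P$. By construction, $X^m$ is the $m$-th tensor power
of the $P$-bimodule $X = X^1$.

Let us show that $X$ is self-conjugate. The morphism $t$ determines a $P_j$-central vector $t^{(j)} \in X_j^2$, with nonzero components
$$
t^{(j)}_{e \overline{e}} = (\mu_{r(e)}/\mu_{s(e)})^{1/2} e_j(s(e)).
$$
The relations \eqref{eqtl} amount to
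\begin{equation} \label{eqzigzag}
(t^{(j)} | t^{(j)}) = \delta, \qquad (t^{(j)} \otimes y \,|\, x \otimes t^{(j)}) = (y|x) \quad \text{for } x, y \in X_j^1.
\end{equation}
Inside $X_j^2$ we have
$$
(t^{(j-1)} - t^{(j)})_\alpha = \sum_w e_{j-1}(w) \otimes \bigl((u_j \boxtimes u_j) t - t\bigr)_{\alpha w}.
$$
Together with lemma \ref{lemcup} this gives
$$
\|t^{(j-1)} - t^{(j)}\|_2 = \|(u_j \boxtimes u_j) t - t\|_2 = \|u_j - \overline{u_j}\|_2 \leq 2^{-j}.
$$
Hence the bounded sequence $t^{(j)}$ converges in the $2$-norm to a vector $t^{(\infty)} \in X^2$. This vector commutes with all $P_j$, and therefore with $P$.
Since the left actions are normal, tensor products and inner products are $\|\cdot\|_2$-continuous on bounded sets. It follows that $t^{(\infty)}$ satisfies
\eqref{eqzigzag} for all $x, y \in X_0^1$, and by right $P$-linearity for all $x, y \in X$. That is, $t^{(\infty)}$ solves \eqref{eqtl}. We conclude that $X$ has
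finite index, and that $H \mapsto X$, $t \mapsto t^{(\infty)}$ defines a unitary tensor functor. This functor is faithful because it preserves the categorical trace.

It remains to determine the bimodule endomorphisms of $X^m$ for $m \geq 0$. Let us write $S^{(j)} \in \E_j^m$ for the operator corresponding to $S \in \Str_m$. For
$S \in \End(H^m)$ let $S^{(\infty)}$ be the image of $S$ under our functor. If $S$ is a diagram, then the matrix coefficients of $S^{(j)}$ between vectors in $X_0^m$ are
obtained from $t^{(j)}$ by taking tensor products and inner products. Hence $S^{(j)}$ converges to $S^{(\infty)}$ in the $2$-norm for all $S \in \End(H^m)$.

Now let $Z$ be a bimodule endomorphism of $X^m$ with $\|Z\| \leq 1$. The conditional expectation of $Z$ onto $\E_j^m$ commutes with $P_j$. It is therefore of the
form $T_j^{(j)}$ for some $T_j$ in the unit ball of $\Str_m$, and $T_j^{(j)}$ converges to $Z$ in the $2$-norm. For $S \in \Str_m$, the component at $v$ of
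$S^{(j-1)} \in \E_j^m$ is
$$
\sum_w e_{j-1}(w) \otimes \bigl(u_j^{\boxtimes m} S (u_j^{\boxtimes m})^*\bigr)^{vw}.
$$
Pairing this with $Z$ yields
$$
\Tr(S^* T_{j-1}) = \bra u_j^{\boxtimes m} S, T_j u_j^{\boxtimes m} \ket,
$$
so that $T_{j-1} = \Psi_{u_j}(T_j)$. By part b) of proposition \ref{propmicro}, the distance from $T_j$ to the finite dimensional algebra $\End(H^m)$ tends to
zero. Hence a subsequence of $(T_j)$ converges to some $S \in \End(H^m)$, and we obtain $Z = S^{(\infty)}$.

For $m = 0$ this shows that $P$ is a factor. It has no minimal projections, so $P \cong R$. For general $m$ it shows that the images of the projections $f_m$ are
irreducible bimodules. They are pairwise inequivalent since their dimensions $d_m$ are distinct. Therefore our functor is full. \qed

\section{Applications} \label{secapp}

In this section we derive consequences of theorem \ref{thmbimodule} for subfactors and for actions of compact quantum groups. We begin with the main result of this paper.

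\begin{theorem} \label{thmindex}
For every real number $\lambda \geq 8$ there exists an irreducible subfactor of the hyperfinite $\mathrm{II}_1$-factor with index $\lambda$. It can be chosen such that its
higher relative commutants are generated by the Jones projections, that is, with principal graph $A_\infty$.
\end{theorem}

\proof Let $\delta = \sqrt{\lambda}$, and let $X$ be the $R$-bimodule corresponding to $H$ in theorem \ref{thmbimodule}. The algebra $\End_R(X)$ of right module maps is an
amplification of $R$, and hence isomorphic to $R$. The relative commutant of the inclusion $R \subset \End_R(X)$ is $\End(H) = \mathbb{C}$. For an irreducible inclusion the
Jones index is the square of the intrinsic dimension of the bimodule \cite{LR}, and this dimension is $t^* t = \delta$. Since $X$ is self-conjugate, the higher relative
commutants are the algebras of bimodule endomorphisms of the tensor powers of $X$. These are the Temperley-Lieb algebras $\End(H^m)$. \qed

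Let us now return to free orthogonal quantum groups. For $Q \in GL_n(\mathbb{C})$ with $Q \overline{Q} = \pm 1$ we write $O^+(Q)$ for the compact dual of $\mathbb{F}O(Q)$. Its
representation category is given by the relations \eqref{eqtl} with $\delta = \tr(Q^* Q)$, where the right hand side of the second relation is replaced by the sign of
$Q \overline{Q}$, see \cite{Banica}, \cite{BdRV}. This family contains $SU_q(2)$, for which $\delta = |q| + |q|^{-1}$. In the next statement $q$ denotes the deformation parameter
and may have either sign. Recall that an action of a compact quantum group $G$ on a factor $M$ is called minimal if it is faithful and $(M^G)' \cap M = \mathbb{C}$.

\begin{theorem}
Let $Q \overline{Q} = \pm 1$ and $\tr(Q^* Q) \geq 2\sqrt{2}$. Then $O^+(Q)$ has a minimal action on a factor with fixed point algebra $R$. In particular, this holds whenever
$n > 2$. For $0 < |q| \leq \sqrt{2} - 1$ the quantum group $SU_q(2)$ has a minimal action on an injective factor.
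\end{theorem}

\proof Let $G = O^+(Q)$. We first claim that there is a fully faithful unitary tensor functor $\pi \mapsto X_\pi$ from the representation category of $G$ to $R$-bimodules.
For $Q \overline{Q} = 1$ this is theorem \ref{thmbimodule}. For $Q \overline{Q} = -1$ we choose an automorphism of $R$ with outer period $2$ and obstruction $-1$, see
\cite{Connes}. The associated bimodule $Y$ is invertible and self-conjugate with sign $-1$. Hence the exterior tensor product of $X$ and $Y$ is a bimodule over
$R \otimes R \cong R$ which satisfies the required relations, and its tensor powers have the same endomorphism algebras as those of $X$. This proves the claim.

By \cite{Neshveyev}, such a functor determines a free action of $G$ on a $C^*$-algebra with fixed point algebra $R$, whose spectral subspaces are multiples of the bimodules $X_\pi$.
Let $M$ be the weak closure of this algebra in the GNS-representation of the invariant state extending the trace of $R$. The action extends to $M$ with the same spectral
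subspaces, and it is faithful since all of these are nonzero. The algebra $R' \cap M$ is invariant, so it is generated by its spectral subspaces. These consist of $R$-central
vectors, and $X_\pi$ has no such nonzero vector if $\pi$ is irreducible and nontrivial. We conclude $R' \cap M = \mathbb{C}$.

Since the action is free, $G \ltimes M$ is Morita equivalent to $R$ and therefore injective. For $G = SU_q(2)$ the dual discrete quantum group is amenable, see \cite{Tomatsu},
so that the double crossed product $B(L^2(G)) \otimes M$ is injective as well. Hence $M$ is injective. \qed

Finally, we remark that the bound $8$ is essential only in \eqref{eqgain}, where we need $q^2 (1 - q)^{-2} \leq 1/2$. The arguments in section \ref{seclimit} apply to every
$\delta > 2$ for which there is a $\delta$-graph satisfying the conclusion of theorem \ref{thmreal}. We do not know whether this conclusion holds for any $\delta$ with
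$2 < \delta < 2\sqrt{2}$.

\end{document}
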